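# The inverse problem of the calculus of variations is universal and undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse problem of the calculus of variations asks which systems of $n$ second-order ordinary differential equations come from a regular Lagrangian. Douglas solved it for $n=2$, at generic points of analytic systems. We show that the solvability of an arbitrary linear system of partial differential equations is an instance of this problem. It follows that no algorithm decides whether a polynomial system has a Lagrangian. It also follows that a smooth system can satisfy every necessary condition on jets and have no Lagrangian on any open set. By a separate construction, we show that for every $n\ge2$ the smooth variational systems form a non-Borel set. The same holds for convex Lagrangians, and for projective Finsler metrizability in every dimension at least three.

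## 1. Introduction

Consider a system
$$\ddot x=f(t,x,\dot x),\qquad x\in\mathbb R^n. \tag{1}$$
Put $v=\dot x$ and $S=\partial_t+v\cdot\partial_x+f\cdot\partial_v$. A *Lagrangian* for (1) is a function $L(t,x,v)$ such that
$$S(L_{v^i})=L_{x^i}\quad(1\le i\le n),\qquad \det L_{vv}\ne0 .$$
Functions are smooth unless we say otherwise. A *formal Lagrangian* at a point is a formal power series at that point which satisfies these equations and has invertible Hessian there.

Set $\Gamma=-\frac12f_v$ and $\Phi=-f_x-\Gamma^2-S\Gamma$. The Hessian $g=L_{vv}$ satisfies the classical Helmholtz conditions [10, 19]:
$$Sg=g\Gamma+\Gamma^Tg,\qquad g\Phi\ \text{ is symmetric}. \tag{2}$$
Bucataru and Constantinescu [6] express the problem through a semi-basic 1-form. Like (2), their conditions involve an unknown object. The goal of the subject is a criterion in terms of $f$ alone.

### Previous results

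For $n=1$ a local Lagrangian always exists (Sonin, Darboux). Douglas [10] classified the case $n=2$, working with analytic data at generic points. For general $n$, the solved cases include:

- $\Phi$ a multiple of the identity (Anderson and Thompson [3]);
- separable systems (Crampin, Prince, Sarlet and Thompson [7]);
- further classes with diagonalizable $\Phi$ (Do and Prince [9]).

Do and Prince also propose a classification scheme in arbitrary dimension. See [18] for the status in 2026. In the negative direction, Kruglikov and Matveev [14] proved that a generic system has no Lagrangian. Their obstruction depends on the 4-jet of $f$, or on the 5-jet if $n=2$.

These results leave open whether a general criterion exists.

### New results

**Theorem A (universality).** *Let $Pu=b$ be a linear system of partial differential equations on an open set $U\subset\mathbb R^d$, of any order and size. There is an explicit autonomous system*
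$$\ddot X=0,\qquad \ddot Y=(\dot X^1)^2\sum_{j=1}^J(X^1)^jF_j(\dot X),\qquad X,Y\in\mathbb R^N, \tag{3}$$
*defined where $\pi:=(\dot X^1,\dots,\dot X^d)\in U$, with the following properties.*

*(a) A solution of $Pu=b$ on an open set $U'\subset U$ gives a Lagrangian on $\pi^{-1}(U')$.*

*(b) A Lagrangian near a point $o$ gives a solution of $Pu=b$ near $\pi(o)$.*

*Both statements hold in the smooth, real-analytic, polynomial and formal classes, provided the data belong to the class. They remain true if free particles $\ddot Z=0$ are adjoined to (3). The $F_j$ are integer polynomials in the velocities, in $b$, and in the coefficients of $P$ and their first derivatives. For a first-order system with $q$ unknowns and $\ell$ equations, $N=d+2+q(d+3)+\ell d$.*

**Theorem B (undecidability).** *For every recursively enumerable set $E\subset\mathbb N$ there are an integer $n$ and a family $\ddot x=f(a;x,\dot x)$, with $f\in\mathbb Z[a,x,v]^n$, such that for $a\in\mathbb N$:*

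- *if $a\notin E$, the system has a real-analytic Lagrangian on all of $\mathbb R^{2n+1}$;*
- *if $a\in E$, it has no formal Lagrangian at the origin.*

*Hence, for some fixed dimension and degree, no algorithm decides whether a polynomial system with integer coefficients has a Lagrangian. This holds for smooth and for analytic Lagrangians, near the origin or globally. The existence of a polynomial Lagrangian is also undecidable.*

**Theorem C (failure of jet criteria).**

*(i) For every $n\ge14$ there is a smooth system on $\mathbb R^{2n+1}$ with no Lagrangian on any nonempty open set, whose infinite jet at each point is that of a system with a global Lagrangian.*

*(ii) There is $c>0$ such that for all large $n$ there is a polynomial system with no Lagrangian on any nonempty open set, whose jet of order $\lfloor 2^{2^{c\sqrt n}}\rfloor$ at each point is that of a polynomial system with a polynomial Lagrangian.*

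By (i), no list of differential invariants, finite or infinite, characterizes smooth variational systems, even on a dense open set. In particular, analyticity cannot in general be dropped from the Cartan–Kähler approach. By (ii), a criterion for analytic systems at generic points must have enormous order.

The last theorem applies already in Douglas's dimension.

**Theorem D (no Borel criterion).** *Let $n\ge2$. In the $C^\infty$ topology, each of the following sets is $\mathbf\Sigma^1_1$-complete, and therefore not Borel:*

*(i) the set of $f\in C^\infty(\mathbb R^{2n+1},\mathbb R^n)$ for which (1) has a Lagrangian near the origin;*

*(ii) the set of smooth sprays on $\mathbb R^{n+1}$ whose geodesics near the origin are, up to orientation-preserving reparametrization, those of a Finsler metric.*

*The same holds with "globally" in place of "near the origin", and also if $L_{vv}$ is required to be positive definite in (i).*

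Sprays and Finsler metrics are not assumed reversible. A criterion built from derivatives, integrals, limits and inequalities by countably many logical operations defines a Borel set. Theorem D excludes all such criteria. The bound $n\ge2$ in (i) is sharp. Non-Borelness is used in the same way in ergodic theory [11].

**Scope.** Theorems B and D concern a prescribed point or the whole space. They do not conflict with Riquier–Janet completion at generic points of analytic systems. The Lagrangians in Theorems A–C are indefinite. We do not determine the least possible $n$ in Theorems B and C(i), or whether those two results have convex versions.

## 2. Proof of Theorem A

A *closure system* on an open set $\Omega\subset\mathbb R^m$, $m\ge2$, consists of functions $a_k^\alpha$ and 1-forms $h_k=\sum_ih_{k,i}\,ds^i$. Here $1\le\alpha\le r$, and $k$ runs over a finite set. A *solution* is a tuple of functions $u_1,\dots,u_r$ for which all the forms
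$$\omega_k=\sum_\alpha u_\alpha\,da_k^\alpha+h_k$$
are closed. We first encode closure systems in the inverse problem, and then encode linear systems as closure systems.

### 2.1 From closure systems to second-order equations

Put $N=m+r$ and $z=\dot X=(s,\rho)\in\Omega\times\mathbb R^r$. Let $e_1,\dots,e_m,e'_1,\dots,e'_r$ be the standard basis of $\mathbb R^N$. Let $F_1,\dots,F_J$ list the following maps:
$$s^ie_l+s^le_i\qquad(1\le i\le l\le m), \tag{4}$$
$$\sum_\alpha a_k^\alpha e'_\alpha+\sum_i\Big(\sum_\alpha\rho_\alpha\,\partial_ia_k^\alpha-h_{k,i}\Big)e_i\qquad(\text{one for each }k). \tag{5}$$
The doubling of variables in (3) is in the spirit of Bateman [4].

**Proposition 1.** *Consider (3) with these $F_j$ and any number of extra free particles.*

*(a) If $\omega_k=d\Theta_k$ on $\Omega'\subset\Omega$ for all $k$, there is a Lagrangian on $\{s\in\Omega'\}$. It is a polynomial in the coordinates and the functions $a_k^\alpha,u_\alpha,\Theta_k$.*

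*(b) A Lagrangian near a point $o$ gives a solution of the closure system near $s(o)$, in the same class of functions.*

*Proof.* Write $F(X^1,z)=\sum_j(X^1)^jF_j(z)$. A prime, or a superscript $(k)$, denotes differentiation in $X^1$. Put $\partial_a=\partial/\partial z^a$.

(a) Let $p(z)=(s,\rho+u(s))$, so that $\det Dp=1$. Each form $F_j\cdot dp$ has a primitive $G_j$. For (4) it is $s^is^l$, and for (5) it is $\sum_\alpha a_k^\alpha(\rho_\alpha+u_\alpha)-\Theta_k$. Define
$$G=\sum_j\frac{(X^1)^{j+1}}{j+1}\,G_j(z),\qquad L=p(z)\cdot\dot Y-z^1G+\tfrac12|\dot Z|^2 .$$
The Hessian of $L$ in $(z,\dot Y)$ has the form $\begin{pmatrix}*&Dp^T\\ Dp&0\end{pmatrix}$, so $\det L_{vv}=\pm1$.

The equations for $Y$ and $Z$ hold because $Sz=0$ and $S\dot Z=0$. For $X^a$ we have
$$S(L_{z^a})=(z^1)^2\big(F\cdot\partial_ap-\partial_aG'\big)-\delta_{a1}z^1G'=-\delta_{a1}z^1G'=L_{X^a}.$$

(b) Call a matrix *special* if its nonzero entries lie in the rows of $Y$ and the columns of $X$. The product of two special matrices is zero. Both $\Gamma$ and $\Phi$ are special, with entries
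$$\Gamma^A_a=-\tfrac12(z^1)^2\partial_aF^A-\delta_{a1}z^1F^A,$$
$$\Phi^A_a=-\delta_{a1}(z^1)^2(F^A)'-S\Gamma^A_a=\tfrac12(z^1)^3\,\partial_a(F^A)' .$$

Suppose $B$ is special and $gB$ is symmetric. By (2),
$$S(gB)=g\Gamma B+(B\Gamma)^Tg+g\,SB=g\,SB,$$
so $g\,SB$ is symmetric too. Starting from $B=\Phi$, we find that $(z^1)^{k+2}\,g\,DF^{(k)}$ is symmetric for every $k\ge1$. Here Jacobians in $z$ are regarded as special matrices.

We may cancel the power of $z^1$. For functions this follows by continuity, and for formal series it holds because they form an integral domain. Taking $k=J,J-1,\dots,1$ in turn shows that each $g\,DF_j$ is symmetric.

Fix the time and the positions at their values at $o$. Regard $p_A=\partial L/\partial\dot Y^A$ as a function of all the velocities. Symmetry of $g\,DF_j$ says exactly that
$$\sum_A dp_A\wedge dF_j^A=0. \tag{6}$$
Write $p_i$ and $\hat p_\alpha$ for the components of $p$ along $e_i$ and $e'_\alpha$.

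Apply (6) to the maps (4). The case $i=l$ gives $dp_i=c_i\,ds^i$. The case $i\ne l$ gives $c_i=c_l=:c$. Then $dc\wedge ds^i=0$ for every $i$. Since $m\ge2$, the function $c$ is constant. The coefficients of $dp_i$ form a row of the invertible matrix $g$, so $c\ne0$.

Now apply (6) to the maps (5), and restrict to the slice through $o$ on which only $s$ varies. The terms with $\rho$ vanish because $\sum_i ds^i\wedge d(\partial_ia_k^\alpha)=0$. What remains is
$$\sum_\alpha d\hat p_\alpha\wedge da_k^\alpha+c\,dh_k=0 .$$
Thus $u_\alpha=\hat p_\alpha/c$, restricted to this slice, solves the closure system. ∎

### 2.2 From linear systems to closure systems

By introducing derivatives as new unknowns, we may assume that $Pu=b$ has first order:
$$\sum_{\alpha,i}A^{\alpha i}_k(s)\,\partial_iu_\alpha+\sum_\alpha B^\alpha_k(s)\,u_\alpha=b_k(s),\qquad 1\le k\le\ell. \tag{7}$$
Add two independent variables $\sigma,\tau$, so that $m=d+2$. Take the $r=q(d+3)+\ell d$ unknown functions $Q_\alpha,V_\alpha,W_\alpha,T_{\alpha i},R_{ki}$ of $(s,\sigma,\tau)$. Require the following forms to be closed:
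$$\begin{aligned}
\omega^1_\alpha&=Q_\alpha\,d\tau+\sum_iT_{\alpha i}\,ds^i,\\
\omega^2_\alpha&=V_\alpha\,d\sigma+W_\alpha\,d\tau-Q_\alpha\,d(\sigma\tau),\\
\omega^3_k&=\sum_{\alpha,i}T_{\alpha i}\,d(\sigma A_k^{\alpha i})-\sum_\alpha W_\alpha\,d(\tau B_k^\alpha)+\sum_iR_{ki}\,ds^i+\sigma b_k\,d\tau .
\end{aligned}$$
This is a closure system.

*Suppose $u$ solves (7).* Put
$$Q_\alpha=u_\alpha,\qquad V_\alpha=\tau u_\alpha,\qquad W_\alpha=\sigma u_\alpha,\qquad T_{\alpha i}=\tau\,\partial_iu_\alpha .$$
Then $\omega^1_\alpha=d(\tau u_\alpha)$ and $\omega^2_\alpha=0$. Let
$$E_k=\sum A_k^{\alpha i}\partial_iu_\alpha=b_k-\sum B_k^\alpha u_\alpha .$$
The coefficients of $d\sigma$ and $d\tau$ in $\omega^3_k$ are $\tau E_k$ and $\sigma E_k$. Hence a unique choice of the $R_{ki}$ gives $\omega_k^3=d(\sigma\tau E_k)$. All the forms are therefore exact, with explicit primitives.

*Conversely, suppose the forms are closed.* From $\omega^1_\alpha$ we obtain
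$$\partial_\sigma Q_\alpha=0,\qquad \partial_\tau T_{\alpha i}=\partial_iQ_\alpha .$$
From $\omega^2_\alpha$ we obtain $\partial_iW_\alpha=\sigma\,\partial_iQ_\alpha$. So $u_\alpha:=\partial_\sigma W_\alpha$ satisfies $\partial_iu_\alpha=\partial_iQ_\alpha=\partial_\tau T_{\alpha i}$. The $d\sigma\wedge d\tau$ component of $d\omega^3_k=0$ reads
$$\sum A_k^{\alpha i}\,\partial_\tau T_{\alpha i}+\sum B_k^\alpha\,\partial_\sigma W_\alpha=b_k .$$
Thus $u$ solves (7) on each slice where $\sigma$ and $\tau$ are constant.

Both passages use only ring operations, differentiation and restriction to coordinate slices. Together with Proposition 1, this proves Theorem A. ∎

## 3. Proof of Theorem B

By the Davis–Putnam–Robinson–Matiyasevich theorem [16], there is $D\in\mathbb Z[a,k_1,\dots,k_d]$ such that $a\in E$ if and only if $D(a,k)=0$ for some $k\in\mathbb N^d$. Here $0\in\mathbb N$.

We use the encoding of Diophantine equations by Euler operators, due to Adler [2] and Denef–Lipshitz [8]. Put $D_a=D(a,s^1\partial_1,\dots,s^d\partial_d)$ and consider
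$$\partial_iw=w\quad(1\le i\le d),\qquad w-(s^1+\dots+s^d)\,\tilde w=1,\qquad D_au=w. \tag{8}$$
In any formal solution at $0$ we have $w=\exp(s^1+\dots+s^d)$. For $u=\sum_{k\in\mathbb N^d} u_ks^k$, the last equation becomes
$$D(a,k)\,u_k=1/k!\qquad(k\in\mathbb N^d).$$

If $a\in E$, this has no solution. If $a\notin E$, then $|D(a,k)|\ge1$ for all $k$. The series $u$ is then entire, and so is $\tilde w=(w-1)/\sum_i s^i$.

The first-order form of (8) has coefficients in $\mathbb Z[a,s]$, so Theorem A gives the required family. Choosing $E$ non-recursive gives undecidability.

For polynomial Lagrangians we use, in the manner of [1], the system
$$D_au=0,\qquad u-\sum_i(s^i-1)w_i=1 .$$
If $D(a,k)=0$, the monomial $u=s^k$ extends to a polynomial solution. Conversely, a polynomial solution has $u(1,\dots,1)=1$. Then $u\neq0$, and every exponent $k$ occurring in $u$ satisfies $D(a,k)=0$. By Theorem A, the associated system (3) has a polynomial Lagrangian exactly when $a\in E$. ∎

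## 4. Proof of Theorem C

### 4.1 The smooth case

On $\mathbb R^3$ put $\zeta=s^1+is^2$ and $\lambda=s^3+i|\zeta|^2$, and let
$$\mathcal L=\partial_{\bar\zeta}-i\zeta\,\partial_{s^3}.$$
Lewy [15] proved that there is $b\in C^\infty(\mathbb R^3,\mathbb C)$ such that $\mathcal L\Theta=b$ has no smooth solution on any nonempty open set.

For complex unknowns $u,w$, require the form
$$\omega=u\,d\zeta+w\,d\lambda+b\,d\bar\zeta$$
to be closed. Its real and imaginary parts define a closure system with $m=3$ and $r=4$. Let $S_b$ be the associated system (3), which has 14 equations. For larger $n$, adjoin free particles.

We have $\mathcal L\zeta=\mathcal L\lambda=0$ and $\mathcal L\bar\zeta=1$. The forms $d\zeta,d\lambda,d\bar\zeta$ are a complex coframe. Hence $d\Theta=\omega$ for some $u,w$ if and only if $\mathcal L\Theta=b$. By Proposition 1(b) and the Poincaré lemma, $S_b$ has no Lagrangian on any nonempty open set.

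Fix $s_0\in\mathbb R^3$. The coefficient of $\partial_{s^1}$ in $\mathcal L$ is $\frac12$. So $\mathcal L\Theta=b$ has a formal solution at $s_0$, found by recursion on the power of $s^1-s_0^1$. By Borel's lemma, this solution is the Taylor series of some $\tilde\Theta\in C^\infty(\mathbb R^3,\mathbb C)$.

Put $\tilde b=\mathcal L\tilde\Theta$. By Proposition 1(a), $S_{\tilde b}$ has a global Lagrangian. It has the same infinite jet as $S_b$ at every point with $s=s_0$. This proves (i).

### 4.2 The polynomial case

We use the following result of Bayer and Stillman [5], based on the ideals of Mayr and Meyer [17].

> There is a constant $C$ such that for every $k\ge1$ there are at most $Ck$ homogeneous monomials and binomials $P_j$, of degrees $d_j\le C$ and in at most $Ck$ variables, whose graded syzygy module has a minimal generator of some degree $D\ge2^{2^k}$.

Call the variables $\xi_1,\dots,\xi_d$. Let $\mathcal Z_e$ be the space of syzygies of degree $e$. Its elements are the tuples $\sigma$ with $\sum\sigma_jP_j=0$ and $\sigma_j$ homogeneous of degree $e-d_j$.

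Let $\mathcal P_e$ be the space of tuples $b$ in which $b_j(s)$ is a homogeneous polynomial of degree $e-d_j$. The pairing $\langle\sigma,b\rangle=\sum_j\sigma_j(\partial)b_j$ between all tuples $\sigma$ of degree $e$ and $\mathcal P_e$ is perfect.

Put $Pu=(P_j(\partial)u)_j$. On homogeneous polynomials of degree $e$, the map $P$ is the transpose of $\sigma\mapsto\sum\sigma_jP_j$. Its image in $\mathcal P_e$ is therefore $\mathcal Z_e^\perp$.

Choose $b\in\mathcal P_D$ orthogonal to $\sum_i\xi_i\mathcal Z_{D-1}$ but not to $\mathcal Z_D$. For some syzygy $\sigma$, the function $\sum\sigma_j(\partial)b_j$ is then a nonzero constant. So $Pu=b$ has no solution on any nonempty open set.

On the other hand, each $\partial_ib$ lies in $\mathcal Z_{D-1}^\perp$. Hence every derivative of $b$ of positive order is the image under $P$ of a polynomial. For any $s_0$, Taylor's formula shows that
$$\tilde b(s)=b(s)-b(s-s_0)$$
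is a linear combination of such derivatives. Thus $Pu=\tilde b$ has a polynomial solution. Moreover, $b$ and $\tilde b$ have the same jet of order $D-C-1$ at $s_0$.

To write $P$ in first-order form, we need at most $C$ new unknowns and equations for each monomial that occurs. So $d,q,\ell=O(k)$, and Theorem A produces systems of size $O(k^2)$. The right side enters them undifferentiated. The systems for $b$ and $\tilde b$ therefore have the same jet of order $D-C-1$ at all points over $s_0$.

Given a large $n$, take $k=\lfloor c_1\sqrt n\rfloor$ with $c_1>0$ small, and adjoin free particles. This proves (ii) with any $c<c_1$. ∎

## 5. Proof of Theorem D

A *tree* is a set of finite sequences of natural numbers that is closed under taking initial segments. The trees form a compact metrizable space. Those with an infinite branch form a $\mathbf\Sigma^1_1$-complete subset [13, Theorem 27.1].

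Each set in Theorem D is $\mathbf\Sigma^1_1$. Indeed, it is the projection of a Borel set of pairs (system, Lagrangian) or (spray, metric). For the local versions, extend the Lagrangian or metric by a cutoff, and impose the conditions on a ball of some radius $1/k$.

It remains to construct a system and a spray, depending continuously on a tree $T$, with the following properties.

- **(I)** If the system has a Lagrangian near the origin, or the spray has a Finsler metric near the origin, then $T$ has an infinite branch.
- **(II)** If $T$ has an infinite branch, then the spray has a global Finsler metric, and the system has a global Lagrangian with positive definite Hessian.

### 5.1 Trees as linear conditions on one function

The binary expansion of an integer $i\ge1$ can be written uniquely as
$$1\,0^{n_1}1\,0^{n_2}1\cdots0^{n_l}1\,0^j,\qquad l,j\ge0 .$$
Put $\operatorname{seq}(i)=(n_1,\dots,n_l)$ and $w(i)=l+1$. Then $w(2^ji)=w(i)$. If $i$ is odd, $\operatorname{seq}(2^{j+1}i+1)$ is $\operatorname{seq}(i)$ followed by $j$.

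Let $J_i=[4^{-i},2\cdot4^{-i}]$, and fix a smooth probability density $\mu_i$ supported in $J_i$. For $g\in C^\infty[0,1]$ put
$$m_i=\int g\mu_i,\qquad c_i=256^{\,i\,w(i)}(m_{2i}-m_1).$$
Let $E(T,\varepsilon)$ be the following homogeneous linear conditions on $g$, for all $i\ge1$:
$$m_{2i+1}=m_1,\qquad c_i=c_{2i}+c_{2i+1},\qquad c_i=0\ \text{ if }\operatorname{seq}(i)\notin T,\qquad c_1=\varepsilon m_1 .$$

**Lemma 2.** *(a) If $\varepsilon\neq0$ and a nowhere vanishing $g\in C^\infty[0,1]$ satisfies $E(T,\varepsilon)$, then $T$ has an infinite branch.*

*(b) If $T$ has an infinite branch, there is $h\in C^\infty(\mathbb R)$, supported in $[0,1]$, such that $1+\varepsilon h$ satisfies $E(T,\varepsilon)$ for every $\varepsilon$. Its $C^2$ norm is bounded by an absolute constant.*

*Proof.* (a) The function $g-m_1$ has a zero in each $J_{2i+1}$, so it is flat at $0$. Hence $m_{2i}-m_1=O(2^{-Mi})$ for every $M$. For fixed $i$, it follows that $c_{2^ji}\to0$ as $j\to\infty$. Iterating $c_i=c_{2i}+c_{2i+1}$ now gives
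$$c_i=\sum_{j\ge0}c_{2^{j+1}i+1}.$$
We have $c_1=\varepsilon m_1\neq0$. Starting at $i=1$, we can therefore pass indefinitely from $i$ to some $2^{j+1}i+1$ while keeping $c_i\ne0$. The sequences $\operatorname{seq}(i)$ lie in $T$ and form an infinite branch.

(b) Let $(n_1,n_2,\dots)$ be a branch. Let $B$ be the set of integers whose binary expansions are initial segments of $1\,0^{n_1}1\,0^{n_2}1\cdots$. Fix a smooth $\chi$ supported in $(3/4,3)$ and equal to $1$ on $[1,2]$. Put
$$h(s)=\sum_{i\in B}256^{-i\,w(i)}\chi(16^is).$$
Since $w(i)\to\infty$ along $B$, this series converges in every $C^M$ norm. The terms have disjoint supports and $w(i)\ge1$, so $\|h\|_{C^2}\le\|\chi\|_{C^2}$.

For $g=1+\varepsilon h$, every $m_i$ with $i$ odd equals $1$. Also $c_i=\varepsilon$ for $i\in B$, and $c_i=0$ otherwise. These values satisfy $E(T,\varepsilon)$. ∎

List the conditions $E(T,\varepsilon)$ as
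$$\int_0^1g\,\kappa_e^{T,\varepsilon}=0\qquad(e=1,2,\dots),\qquad \kappa_e^{T,\varepsilon}\in C_c^\infty(0,1).$$
We use one enumeration for all $T$, and take $\kappa_e^{T,\varepsilon}=0$ when a condition is absent. For fixed $e$ and $\varepsilon$, the map $T\mapsto\kappa_e^{T,\varepsilon}$ is locally constant and takes at most two values.

### 5.2 The spray and the system

For $v=(v^0,\dots,v^n)$ with $v^0>0$, write
$$z=(v^1,\dots,v^n)/v^0=(\xi,y),\qquad \xi\in\mathbb R^{n-1}.$$
We regard functions of $z$ as 0-homogeneous functions of $v$.

A *Minkowski norm* is a positive, positively 1-homogeneous smooth function $\mathcal N$ on $\mathbb R^{n+1}\setminus0$ such that $\mathcal N^2$ has positive definite Hessian. This is an open condition in the $C^2$ topology on the unit sphere. It implies that $z\mapsto\mathcal N(1,z)$ has positive definite Hessian.

**Reference norm.** Fix a Minkowski norm $\mathcal N_0$ such that
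$$\mathcal N_0(1,z)=1+\tfrac12|z|^2\quad\text{on a box } Q=\{|\xi|<4\delta,\ |y|<4\delta\},\qquad\delta<\tfrac14 .$$
To obtain it, add to the Euclidean norm the $O(|z|^4)$ difference, cut off close to $z=0$. Put $\eta_0=\partial\mathcal N_0/\partial v^n$. This function is 0-homogeneous and nondecreasing in $v^n$. It equals $y$ over $Q$, and equals $\pm1$ at $\pm e_n$.

**The kernel.** From now on $k\ge k_0$, where $k_0$ is large and independent of $T$. In particular $4^{1-k_0}<\delta$. Put $\varepsilon_k=2^{-k^2}$ and $\xi_{k,e}=(4^{-k}2^{-e},0,\dots,0)$. Define
$$K(\xi,s)=\sum_{k\ge k_0}\sum_{e\ge1}\beta_{k,e}(\xi)\,\kappa_e^{T,\varepsilon_k}(4^ks-1).$$
The bump functions $\beta_{k,e}$ are chosen independently of $T$ so that:

- they are supported in $\{\xi_1>0,\ |\xi|<\delta\}$, with disjoint supports for each fixed $k$;
- $\beta_{k,e}(\xi_{k,e})\ne0$;
- the $(k,e)$ term of $K$ has $C^{k+e}$ norm at most $2^{-k-e}$ for every $T$.

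Then $K$ is smooth, depends continuously on $T$, and satisfies $\|K\|_{C^2}\le2^{1-k_0}$. For each $\xi$, the map $s\mapsto s+K(\xi,s)$ is a diffeomorphism of $\mathbb R$. It preserves each $J_k$ and is the identity elsewhere.

Define a smooth 0-homogeneous function $\eta$ by
$$y=\eta+K(\xi,\eta)\quad\text{over }Q,\qquad \eta=\eta_0\quad\text{elsewhere}.$$

**Two vector fields.** Call the intervals $(2\cdot4^{-k},4\cdot4^{-k})$ the *gaps*, and put $y_k=3\cdot4^{-k}$. Fix smooth functions as follows:

- $\beta(y)$ vanishes outside the gaps, and $\beta'(y_k)\ne0$ for all $k$;
- $b(\xi)$ is supported in $|\xi|<\delta$ and equals $\xi_1$ near $0$;
- $\chi_1(s)$ is supported in $(-\delta,\delta)$ and equals $s$ near $0$.

Put $H_2=b(\xi)\beta(y)$ and
$$\Psi_1=v^0\chi_1(\eta)\,e_n,\qquad \Psi_2=v^0\,(0,\nabla_zH_2).$$
Both $H_2$ and $\Psi_2$ are extended by zero outside the cone over $Q$.

**The equations.** Let $\theta(t)=\theta_0e^{-1/t}$ for $t>0$, and $\theta(t)=0$ for $t\le0$. Set
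$$\mathcal V_t=\mathrm{id}+\theta(t)\Psi_1+\theta(t)^2\Psi_2 .$$
The $\Psi_j$ are 1-homogeneous, and their first derivatives are bounded uniformly in $T$. For small $\theta_0>0$, each $\mathcal V_t$ is therefore a diffeomorphism of $\mathbb R^{n+1}\setminus0$. It preserves $v^0$. Write its restriction to $v^0=1$ as $V_t=\mathrm{id}+\theta\psi_1+\theta^2\psi_2$.

The spray on $\mathbb R^{n+1}\ni q=(t,x)$ and the system on $\mathbb R^n$ are
$$q''=t'\,(\partial_t\mathcal V_t)(\mathcal V_t^{-1}q'),\qquad\qquad \ddot x=(\partial_tV_t)(V_t^{-1}\dot x). \tag{9}$$
They say that $\mathcal V_t^{-1}q'$ and $V_t^{-1}\dot x$ are constant along solutions. Both depend continuously on $T$.

The solutions of the system are the geodesics of the spray with $t'=1$. Hence a Finsler metric for the spray restricts on $v^0=1$ to a Lagrangian for the system, with positive definite Hessian. So it suffices to prove (I) for the system and (II) for the spray.

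### 5.3 Proof of (I)

Let $L$ be a Lagrangian near the origin, and put $\Lambda(z)=L(0,0,z)$. The solutions of the system are
$$x(t)=x_0+\int_0^tV_\tau(z)\,d\tau .$$
By the Euler–Lagrange equations, the 2-form $\sum_i dL_{v^i}\wedge dx^i(t)$ in the variables $(z,x_0)$ is independent of $t$.

Evaluate it at $t=0$, at a point $(z,0)$. It equals $\sum\Lambda_{ij}\,dz^j\wedge dx_0^i+C$, where $C$ involves only the $dx_0^i$. Evaluating it at time $t$ shows that it vanishes on the subspace $dx_0=-M_t\,dz$, where $M_t=\int_0^tDV_\tau\,d\tau$. Hence, for all vectors $a,a'$,
$$\Lambda''(a',M_ta)-\Lambda''(a,M_ta')+C(M_ta,M_ta')=0 .$$
For $t<0$ we have $M_t=tI$, so $C=0$. Thus $\Lambda''M_t$ is symmetric for all small $t$ and $z$. Differentiate in $t$. Since $\theta$ and $\theta^2$ are linearly independent on every interval $(0,t_0)$, we obtain
$$\Lambda''D\psi_1\ \text{ and }\ \Lambda''D\psi_2\ \text{ are symmetric near }z=0. \tag{10}$$
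These are the entropy conditions familiar from conservation laws [12].

The first condition in (10) says $d\Lambda_y\wedge d\eta=0$. So $\Lambda_y=\varphi(\eta)$ near $0$ for a smooth function $\varphi$. Put $g=\varphi'$. Since $\Lambda''$ is invertible, $g(0)\ne0$.

Let $k$ be large. Near $y=y_k$ we have $\eta=y$, and therefore $\Lambda_{\xi_1y}=0$ and $\Lambda_{yy}=g(y)$. Near the origin, $D\psi_2$ is the Hessian of $\xi_1\beta(y)$. The $(\xi_1,y)$ entry of the second condition in (10) thus gives
$$\Lambda_{\xi_1\xi_1}(\xi,y_k)=g(y_k).$$
So $\Lambda(\xi,y_k)$ is a polynomial in $\xi_1$ on an interval of the $\xi_1$-axis about $0$. This interval does not depend on $k$.

Substituting $y=s+K(\xi,s)$ and integrating by parts, we get
$$\Lambda(\xi,y_k)-\Lambda(\xi,y_{k+1})=\int_{y_{k+1}}^{y_k}\varphi(s)\,ds-\int_{J_k}g(s)K(\xi,s)\,ds. \tag{11}$$
On that interval of the axis, the last integral is therefore a polynomial in $\xi_1$. It vanishes for $\xi_1\le0$, so it vanishes identically.

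Evaluating it at the points $\xi_{k,e}$ shows that $s\mapsto g(4^{-k}(s+1))$ satisfies $E(T,\varepsilon_k)$. For large $k$ this function has no zero on $[0,1]$. By Lemma 2(a), $T$ has an infinite branch.

### 5.4 Proof of (II)

Take $h$ from Lemma 2(b), and put
$$g(s)=1+\sum_{k\ge k_0}\varepsilon_kh(4^ks-1),\qquad\varphi(s)=\int_0^sg .$$
Since $\varepsilon_k=2^{-k^2}$, the function $g$ is smooth. It equals $1$ outside the intervals $J_k$, and
$$\int_{J_k}g(s)K(\xi,s)\,ds=0\qquad\text{for all }k,\xi. \tag{12}$$

Fix a smooth $\chi_2$ supported in $(-3\delta,3\delta)$ and equal to $1$ on $[-2\delta,2\delta]$. Define
$$\mathcal N(v)=\mathcal N_0(v)+\chi_2(\eta_0(v))\int_{-\infty}^{v^n}\big(\varphi(\eta)-\eta_0\big)(v^0,\dots,v^{n-1},s)\,ds .$$
The integrand vanishes where $\eta_0\le0$, and the support of $\chi_2(\eta_0)$ avoids $\pm e_n$. So $\mathcal N$ is smooth and 1-homogeneous.

As $k_0\to\infty$, both $g-1$ and $K$ tend to $0$ in $C^2$, uniformly in the tree and the branch. Hence $\mathcal N\to\mathcal N_0$ in $C^2$ on the unit sphere, with the same uniformity.

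Let $p=\nabla\mathcal N$ and $H_1=\int_0^\eta\chi_1(s)g(s)\,ds$. We claim that
$$\Psi_j\cdot dp=v^0\,dH_j\qquad(j=1,2). \tag{13}$$

For $j=1$, this holds because $p_n=\varphi(\eta)$ where $|\eta_0|<2\delta$, and this set contains the support of $\chi_1(\eta)$.

For $j=2$, both sides vanish unless $z\in Q$ and $y$ lies in a gap. There, the substitution used in (11), together with (12), gives
$$\mathcal N(1,z)=1+\tfrac12|\xi|^2+\int_0^y\varphi(\eta(\xi,s))\,ds=1+\tfrac12|\xi|^2+\int_0^y\varphi(s)\,ds .$$
Since $g=1$ on the gaps, the Hessian of this function is the identity. Thus $dp_i=dz^i$ for $1\le i\le n$, which proves (13).

Put $H=\theta H_1+\theta^2H_2$ and define $\mathcal F$ by
$$\mathcal F(t,\mathcal V_tv)=p(v)\cdot\mathcal V_tv-v^0H(t,v).$$
Differentiate in $v$. Using $v\cdot dp=0$, equation (13), and the fact that $\mathcal V_t$ preserves $v^0$, we find
$$(\nabla_v\mathcal F)(t,\mathcal V_tv)=p(v)-H(t,v)\,e_0. \tag{14}$$

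Choose first $k_0$ large and then $\theta_0$ small, both independently of $T$. By (14), $\mathcal F(t,\cdot)$ is then $C^2$-close to $\mathcal N_0$ on the unit sphere, for all $t$. So $\mathcal F$ is a Finsler metric on $\mathbb R^{n+1}$.

By (14), the momenta $\mathcal F_{v^i}$ with $i\ge1$ are constant along the geodesics of the spray (9). Since $\mathcal F$ does not depend on $x$, its Euler–Lagrange expressions $\mathcal E_1,\dots,\mathcal E_n$ vanish on the spray. Homogeneity gives $\sum_{a=0}^nv^a\mathcal E_a=0$. Hence $\mathcal E_0$ vanishes where $v^0\ne0$, and everywhere by continuity.

The geodesics of the spray are therefore reparametrized geodesics of $\mathcal F$. This proves (II) and Theorem D. ∎
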